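\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\kf}{\mathcal F}
\newcommand{\kh}{\mathcal H}
\newcommand{\kk}{\mathcal K}
\newcommand{\ko}{\mathcal O}
\newcommand{\kx}{\mathcal X}
\newcommand{\GL}{{\rm GL}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Singularities of the base of a Lagrangian fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
Exactly $21$ quotient surface singularities occur transversally on bases of Lagrangian fibrations, and exactly $16$ if the total space is smooth. As a consequence, the base of a Lagrangian fibration of a locally factorial, projective, primitive symplectic fourfold is $\PP^2$. For symplectic manifolds, only finitely many singularities occur in each dimension, and exactly $18$ in dimension six.
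\end{abstract}

\maketitle

The normal base $B$ of a Lagrangian fibration $f\colon X\to B$ of a projective, irreducible symplectic manifold of dimension $2n$ is $\PP^n$. For smooth $B$ this is due to Hwang \cite{Hw}. For $n=2$, Ou \cite{Ou} reduced it to the absence of $E_8$-singularities, which Huybrechts and Xu \cite{HX} established by a local argument, see also \cite{BK}. The general case was recently proved by OpenAI \cite{OAI}, see also \cite{Kim,Li1}.

If $X$ is singular or not compact, then $B$ can be singular \cite{HO,Ma2,MX}, and one would like to know which singularities appear. For smooth $X$ they are quotient singularities, by Z.\ Xu \cite{Xu} and Liu \cite{Li2}. M\"uller and Z.\ Xu \cite{MX} showed that every element of the local group has an eigenvalue one, so that no singularity is isolated. This leaves infinitely many candidates already for $n=3$, among them $E_8\times\CC$, and it does not apply to singular $X$. We give the complete answer in codimension two and for smooth sixfolds.

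Throughout, a \emph{symplectic variety} is a normal complex space $X$ of dimension $2n$ with a symplectic form $\sigma$ on $X_{\rm reg}$ that extends holomorphically to a resolution. A projective one is \emph{primitive} if $H^1(X,\ko_X)=0$ and $H^0(X_{\rm reg},\Omega^2)=\CC\sigma$. A \emph{Lagrangian fibration} is a projective morphism with connected fibres onto a normal space, whose general fibre is a Lagrangian abelian variety in $X_{\rm reg}$.

The first result extends the theorem of Huybrechts--Xu to singular fourfolds.

\begin{thm}\label{thm:global}
Let $f\colon X\to B$ be a Lagrangian fibration of a projective, primitive symplectic fourfold. Then $B\simeq\PP^2$ if and only if every Weil divisor on $B$ pulls back to a Cartier divisor on $X$. In particular, $B\simeq\PP^2$ if $X$ is locally factorial.
\end{thm}

It follows from a local classification, which is the main result of this paper. A finite linear group is called \emph{small} if it contains no quasi-reflection. We write $\frac1m(1,q)$ for the group generated by ${\rm diag}(\zeta_m,\zeta_m^q)$, where $\zeta_m=e^{2\pi i/m}$ and $1\le q<m$ is prime to $m$.

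\begin{thm}\label{thm:local}
Let $G\subset\GL(2,\CC)$ be small and non-trivial, and let $n\ge2$.

{\rm (i)} The germ $(\CC^2/G\times\CC^{n-2},0)$ occurs on the base of a Lagrangian fibration of a symplectic variety if and only if $G$ is conjugate to one of the sixteen cyclic groups
\begin{equation}\label{eq:cyc}
\begin{gathered}
\tfrac1m(1,q)\ \text{ with } m\le6,\\
\tfrac17(1,3),\quad\tfrac18(1,3),\quad\tfrac18(1,5),\quad\tfrac1{10}(1,3),\quad\tfrac1{12}(1,5),\quad\tfrac1{12}(1,7),
\end{gathered}
\end{equation}
or to one of the five groups
\begin{equation}\label{eq:noncyc}
Q_8,\quad Q_{12},\quad T_{24},\quad\langle\zeta_3\rangle\times Q_8,\quad
G_{24}=\left\langle{\rm diag}(\zeta_3,\zeta_3^{-1}),\mat01i0\right\rangle.
\end{equation}
Here $Q_8,Q_{12},T_{24}\subset{\rm SL}(2,\CC)$ are the groups of type $D_4,D_5,E_6$.

{\rm (ii)} It occurs with $X$ smooth if and only if $n\ge3$ and $G$ is conjugate to a group in \eqref{eq:cyc}.
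\end{thm}

So the Du Val singularities that occur are $A_1,\dots,A_5,D_4,D_5,E_6$. In particular, $E_8$ is impossible in every dimension, however singular $X$ may be. If $X$ is smooth or projective, then $B$ is of klt type \cite{MX,Am}, and outside a subset of codimension three all its singularities have the shape considered here \cite[Prop.\ 9.3]{GKKP}. In higher codimension we prove the following.

\begin{thm}\label{thm:all}
Let $X\to B$ be a Lagrangian fibration of a symplectic manifold of dimension $2n$.

{\rm (i)} The germs $(B,b)$ belong to a finite list that depends only on $n$.

{\rm (ii)} The fundamental group of every fibre is torsion free and virtually abelian.

{\rm (iii)} At a general point of any component of ${\rm Sing}(B)$, the base has a cyclic quotient singularity.

{\rm (iv)} For $n=3$, exactly $18$ singular germs occur: $\CC^2/G\times\CC$ with $G$ in \eqref{eq:cyc}, and the quotients of $\CC^3$ by the dihedral subgroups of ${\rm SO}(3)$ of order four and eight.
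\end{thm}

For $n\ge4$ we do not determine the list in (i) beyond codimension two.

As in \cite{HX}, we pass to a smooth local cover of $B$ and study one-parameter degenerations. The information is extracted from the growth of the Hodge metric, which singles out a weighted blow-up of a transversal surface. Its weights satisfy congruences of a kind known for the scaling dimensions of scale invariant special K\"ahler geometries \cite{ALM,AM,CC}. The point of Section \ref{sec:div} is to obtain them without a $\CC^*$-action. Section \ref{sec:pi} also uses the theorem of Z.\ Xu and Liu and a result of de Cataldo--Kim--Schnell \cite{dCKS}.

\section{Small subgroups of $\GL(2,\CC)$}

This section contains the arithmetic behind the two lists. The condition studied here will be derived from geometry in Section \ref{sec:div}.

\subsection{}
Call a pair $(\lambda,\mu)\in\QQ^2$ \emph{cyclotomic} if the monic quartic with roots $e^{\pm2\pi i\lambda}$, $e^{\pm2\pi i\mu}$ has integer coefficients. Let $L=\ZZ^2+\ZZ\cdot(1/m,q/m)$. We say that $\frac1m(1,q)$ is \emph{admissible} if there are rational numbers $\Delta_1,\Delta_2\ge1$ and $0<\kappa_1,\kappa_2\le1$ such that
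\begin{equation}\label{eq:adm}
\lambda_i(w)=\frac{w_i}{\Delta_i},\qquad
\mu_i(w)=\frac{w_i}{\Delta_i}+\kappa_i\Big(w_j-\frac{\Delta_j}{\Delta_i}w_i\Big)
\end{equation}
is a cyclotomic pair for all $w\in L$ and $\{i,j\}=\{1,2\}$. Exchanging the two coordinates replaces $q$ by its inverse $q'$ modulo $m$.

\begin{prop}\label{prop:cyc}
An admissible group is conjugate to one in \eqref{eq:cyc}.
\end{prop}

\begin{proof}
We may assume $m\ge7$. Put $r_i=m\Delta_i\ge m$ and evaluate \eqref{eq:adm} at $w=(1/m,q/m+l)$ for $l=0,1,2$. The denominator $r$ of $\lambda_1(w)=1/r_1\le1/7$ satisfies $\varphi(r)\le4$. Hence $r_1\in\{8,10,12\}$, and the quartic is the $r_1$-th cyclotomic polynomial. Therefore $r_1\mu_1(w)$ is congruent modulo $r_1$ to $\pm3,\pm3,\pm5$, respectively.

The three numbers $\mu_1(w)$ form an arithmetic progression with difference $\kappa_1$. Modulo $\ZZ$ they take at most two values, and these do not differ by $1/2$. So $\kappa_1=1$. Now $l=0$ gives
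\begin{equation}\label{eq:cong}
\frac{qr_1-r_2}{m}\in
\begin{cases}
\{2,4\}+8\ZZ&\text{if }r_1=8,\\
\{2,6\}+10\ZZ&\text{if }r_1=10,\\
\{4,6\}+12\ZZ&\text{if }r_1=12.
\end{cases}
\end{equation}
The same holds for $(q',r_2,r_1)$ in place of $(q,r_1,r_2)$.

If $r_1=r_2$, then $(q-1)/m$ lies in $\{\frac14,\frac12\}$, $\{\frac15,\frac35\}$, $\{\frac13,\frac12\}$, respectively. As $7\le m\le r_1$, the pair $(m,q)$ is one of
\[(8,3),\ (8,5),\ (9,4),\ (10,3),\ (10,7),\ (12,5),\ (12,7).\]
Since $(m,q')$ has to be among them too, $(9,4)$ is excluded. The groups $\frac1{10}(1,3)$ and $\frac1{10}(1,7)$ are conjugate.

If $r_1\ne r_2$, then $m\le10$. By \eqref{eq:cong} we have $qr_1\equiv r_2\bmod m$, so $\gcd(r_1,m)=\gcd(r_2,m)$. Together with $r_i\ge m$, this leaves only $m=7$. For $(r_1,r_2)=(10,12)$ one finds $q=4$, which violates \eqref{eq:cong}. The pairs $(8,10)$ and $(8,12)$ give $q=3$ and $q=5$, and these define conjugate groups.
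\end{proof}

\subsection{}
A small subgroup of $\GL(2,\CC)$ acts freely on $\CC^2\setminus\{0\}$, so its abelian subgroups are cyclic.

\begin{prop}\label{prop:noncyc}
Let $G\subset\GL(2,\CC)$ be small and not cyclic. If all its non-trivial cyclic subgroups are admissible, then $G$ is conjugate to a group in \eqref{eq:noncyc}.
\end{prop}

\begin{proof}
We use Brieskorn's list \cite[Satz 2.9]{Br}. The scalars in $G$ form a group of even order $2s$, and $G$ is determined up to conjugacy by $s$ and by its image $\bar G\subset{\rm PGL}(2,\CC)$. Either $\bar G$ is dihedral of order $2r\ge4$ with $\gcd(r,s)=1$, or it is tetrahedral, octahedral, or icosahedral and $s$ is odd.

Proposition \ref{prop:cyc}, applied to the scalars, gives $s\le3$. Applied to the pre-image of a cyclic subgroup of $\bar G$ of order $r$, it gives $2sr\le12$. If $s=1$, then $G\subset{\rm SL}(2,\CC)$. All its elements then have order at most six, so $G$ is $Q_8$, $Q_{12}$, or $T_{24}$. If $s=2$, then $\bar G$ is dihedral of order six and $G=G_{24}$. If $s=3$, then $\bar G$ has order four and $G=\langle\zeta_3\rangle\times Q_8$.
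\end{proof}

\section{Degenerations along arcs}

Let $f\colon X\to B$ be a Lagrangian fibration. We work near a point $b\in B$ and shrink $B$ whenever convenient. Fix a projective resolution $\tilde X\to X$ and write $\tilde f\colon\tilde X\to B$.

By Matsushita \cite{Ma1}, see also \cite[Prop.\ 114]{dCKS}, the morphism $f$ is equidimensional. His argument also shows that \emph{$\sigma$ pulls back to zero on any manifold that maps into a fibre of $\tilde f$}. Indeed, $R^2\tilde f_*\ko_{\tilde X}\simeq R^2\tilde f_*\omega_{\tilde X}$ is torsion free by the theorem of Koll\'ar and Takegoshi, so its section $[\bar\sigma]$ is zero. By Hodge theory, $\sigma$ then vanishes on a resolution of each subvariety of a fibre.

\subsection{}
A \emph{chart} at $b$ is an identification $B=U/G$, where $U\subset\CC^n$ is a ball whose centre maps to $b$ and $G\subset{\rm U}(n)$ is finite, such that the normalization $Y$ of $U\times_BX$ is \'etale over $X$ in codimension one. By equidimensionality, the last condition is automatic if $G$ is small. We fix a chart.

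Let $B^\circ\subset B$ be a smooth, dense, Zariski open set over which $f$ is smooth and $U\to B$ is \'etale, and let $U^\circ$ be its pre-image. On $B^\circ$ we have the flat bundle $(\kh,\nabla)$ with fibres $H^1(F,\CC)$ and its subbundle $\kf$ with fibres $H^{1,0}(F)$. Here $F$ denotes a smooth fibre of $f$. Contraction with $\sigma$ is an isomorphism
\[\theta\colon T_{B^\circ}\xrightarrow{\ \sim\ }\kf.\]
As a one-form with values in $\kh$, it is $\nabla$-closed because $d\sigma=0$.

Embed $X\subset B\times\PP^N$ and let $\omega$ be the pull-back of the Fubini--Study form. It defines the Hodge metric on $\kf$ and hence a metric $\|\cdot\|$ on $B^\circ$ and $U^\circ$. Up to a constant, its K\"ahler form is the fibre integral of
\[\Psi=\sigma\wedge\bar\sigma\wedge\omega^{n-1}.\]
This is the special K\"ahler metric. For compact hyperk\"ahler manifolds the next estimate is well known, cf.\ \cite{LT}.

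\begin{lem}\label{lem:lower}
Near $0\in U$, the metric $\|\cdot\|$ is bounded below by a positive multiple of the Euclidean metric.
\end{lem}

\begin{proof}
We have to bound $\|du\|$ for a coordinate $u$ on $U$. The Hamiltonian vector field $v$ of $u$ is defined on $Y$ outside codimension two. Its image in the pull-back of $T_{\PP^N}$ extends to $Y$ by normality, so $|v|_\omega$ is bounded near the central fibre.

On $F$ the field $v$ is translation invariant. Up to a constant, $\|du\|^2$ is its squared length for the flat K\"ahler form in the class $[\omega|_F]$. That form is the average of the translates of $\omega|_F$. Hence $\|du\|^2$ is a constant times the average of $|v|^2_\omega$ over $F$.
\end{proof}

\subsection{}\label{ss:hodge}
Let $P$ be a polydisc and let $\psi\colon P\to B$ map the complement of $\{x_1\cdots x_l=0\}$ into $B^\circ$. After extracting roots of $x_1,\dots,x_l$, the monodromy is unipotent. We call this a \emph{unipotent cover}. On it we use the following standard facts \cite{Sch,FC}.

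The bundles $\kf\subset\kh$ have canonical extensions $\bar\kf\subset\bar\kh$, compatible with pull-back, and $\bar\kh/\bar\kf\simeq\bar\kf^*$. In a suitable frame, $\nabla=d+\sum N_i\,dx_i/x_i$ with commuting, constant, nilpotent $N_i$. At the origin,
\begin{equation}\label{eq:FW}
\bar\kf_0\cap\textstyle\sum{\rm Im}(N_i)=0,
\end{equation}
since the sum is the weight zero part of the limit mixed Hodge structure. In a frame of $\bar\kf$, the Hodge metric is bounded below by a positive constant and above by a multiple of $-\log|x_1\cdots x_l|$.

\begin{lem}\label{lem:ext}
On a unipotent cover, $\psi^*\theta$ is a holomorphic section of $\Omega^1_P\otimes\bar\kf$. If $P$ is a bidisc and $\psi$ is constant on $\{x_1=0\}$, then $\theta(\partial_{x_2})$ vanishes along $\{x_1=0\}$.
\end{lem}

\begin{proof}
Let $\kx$ be a resolution of the main component of $P\times_B\tilde X$. The form $\Psi$ is smooth on $\kx$, which is proper over $P$. So the functions $\|\theta(\partial_{x_j})\|^2$ are locally integrable on $P$. The coefficients of $\theta(\partial_{x_j})$ in a frame of $\bar\kf$ are then locally $L^2$ and extend holomorphically.

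For the second assertion, let $\chi\ge0$ be a test function of $x_2$. By the Poincar\'e--Lelong formula, the integral of $\chi\Psi$ over the divisor ${\rm div}(x_1-c)$ on $\kx$ is continuous in $c$. It is zero for $c=0$, because then all components map into one fibre of $\tilde f$. Hence $\int_{x_1=c}\chi\,\|\theta(\partial_{x_2})\|^2$ tends to zero with $c$. The lower bound for the metric on $\bar\kf$ gives the claim.
\end{proof}

\subsection{}\label{ss:arcs}
An \emph{arc} is a holomorphic map $\gamma\colon\DD\to B$ from a small disc, with coordinate $t$, such that $\gamma(\DD^*)\subset B^\circ$. Let $T$ be its monodromy on $H_1(F,\ZZ)$ and let $t=s^d$ be a unipotent cover.

Suppose $\xi_1,\dots,\xi_r$ are independent sections of $\gamma^*T_{B^\circ}$ that become holomorphic sections of $\bar\kf$. Then there are a basis $e_1,\dots,e_n$ of $\bar\kf$, consisting of eigenvectors of the deck group, and rational numbers $0\le\lambda_1\le\dots\le\lambda_r$, such that the $t^{\lambda_j}e_j$ span the same $\CC\{t\}$-module as the $\xi_j$. To see this, write the $\xi_j$ in any eigenbasis, use an entry of least order to clear its row and column, and repeat. All these operations are equivariant.

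We call the $\lambda_j$ the \emph{exponents} of $(\xi_j)$. They have two interpretations.
\begin{enumerate}
\item[(a)] The singular values of $\|\cdot\|$ in the frame $(\xi_j)$ are $|t|^{\lambda_j+o(1)}$.
\item[(b)] The deck transformation $s\mapsto\zeta_ds$ acts on $e_j$ by $e^{-2\pi i\lambda_j}$ for $j\le r$. Its eigenvalues on $e_1,\dots,e_n$, together with their inverses, are the eigenvalues of $T$.
\end{enumerate}
The last statement holds because the deck transformation acts on $\bar\kh_0$ as the semisimple part of the monodromy, up to inversion.

Let $g\in G$. Choose linear coordinates $u_j$ and rational numbers $0\le w_1\le\dots\le w_n$ with $g={\rm diag}(e^{2\pi iw_j})$. For general $c\in U$, the formula
\[t\mapsto(c_1t^{w_1},\dots,c_nt^{w_n})\]
defines an arc in $B$, which we call a \emph{general arc of weight $w$}. The $g$-invariant vector fields $u_j\partial_{u_j}$ form a frame along it.

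\begin{prop}\label{prop:exp}
Along a general arc of weight $w$, the section $\theta(u_j\partial_{u_j})$ of $\bar\kf$ is holomorphic, and it vanishes at the origin if $w_j>0$. The exponents of this frame satisfy $\lambda_j\le w_j$, and $\lambda_j>0$ if $w_j>0$. The eigenvalues of $T$ are $e^{\pm2\pi i\lambda_j}$.
\end{prop}

\begin{proof}
Choose $d$ with all $dw_j\in\ZZ$. As $c$ is general, the map $(s,c)\mapsto(c_js^{dw_j})_j$ sends all points with $s\ne0$ near $(0,c)$ into $U^\circ$. Lemma \ref{lem:ext}, applied to the bidisc with coordinates $(s,c_j)$, proves the first assertion. So the number of vanishing exponents is at most the number of vanishing $w_j$.

The Euclidean singular values of the frame are $|t|^{w_j+o(1)}$. Hence $\lambda_j\le w_j$ follows from (a), Lemma \ref{lem:lower}, and the min-max principle. The last assertion is (b).
\end{proof}

\begin{cor}\label{cor:finite}
Every eigenvalue of an element of $G$ has order at most $\max\{r\mid\varphi(r)\le2n\}$. In particular, for given $n$ only finitely many quotient singularities occur on bases of Lagrangian fibrations of symplectic varieties.
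\end{cor}

\begin{proof}
If an eigenvalue has order $m>1$, then some $g\in G$ has the eigenvalue $\zeta_m$, and we can take $w_j=1/m$ for some $j$. Then $0<\lambda_j\le1/m$, so the denominator $r$ of $\lambda_j$ is at least $m$. As $T\in\GL(2n,\ZZ)$, we have $\varphi(r)\le2n$.

Thus the exponent of $G$ is bounded in terms of $n$, and by Burnside's theorem so is its order. This leaves finitely many conjugacy classes in $\GL(n,\CC)$.
\end{proof}

\subsection{}
We will also need to lift arcs to $X$. The following is a topological form of the Ogg--Shafarevich description of torsors over a punctured disc. For an arc, let $\kx=\DD\times_BX$ and let $\kx^*$ be the part over $\DD^*$. Put $H=H_1(F,\QQ)$ and $H_T=H/(T-1)H$.

\begin{lem}\label{lem:section}
{\rm (i)} If $H_T=0$, then the arc lifts to $X$.

{\rm (ii)} Suppose $H_T\to H_1(X,\QQ)$ is injective. Let $\ell$ be a loop in $\kx^*$ of degree one over $\DD^*$ whose class in $H_1(X,\QQ)$ is zero. Then $\ell$ is null-homotopic in $X$.
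\end{lem}

\begin{proof}
Over the field of convergent Laurent series, $\kx$ is a torsor under an abelian variety $J$. A multisection $\{x_i\}$ defines a finite \'etale map $\phi\colon\kx^*\to J$ by $x\mapsto\sum(x-x_i)$. Pull back the flat structure of the bundle of real tori $J\to\DD^*$. The leaves lying over torsion points are holomorphic multisections. They are algebraic over the field of Laurent series, so by properness they extend over $t=0$.

Identify the universal cover of $F$ with $H\otimes\RR$, with the origin lying over $\phi^{-1}(0)$. An element $\ell\in\pi_1(\kx^*)$ acts on it by an affine map $x\mapsto T^{\deg\ell}x+\tau(\ell)$, with $\tau(\ell)\in H$. The induced map $\tau\colon\pi_1(\kx^*)\to H_T$ is a homomorphism and restricts to the natural map on $\pi_1(F)$. The leaf through the origin gives a loop $\delta$ of some degree $e>0$ with $\tau(\delta)=0$, and $\delta$ bounds a disc in $\kx$.

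If $\ell$ has degree one, then $\ell^e\delta^{-1}\in\pi_1(F)$ has class $e\tau(\ell)$ in $H_T$. In both (i) and (ii) this class is zero. So the affine map of $\ell$ has a fixed point in $H$. The leaf through this point is a holomorphic section over $\DD^*$ whose boundary loop is freely homotopic to $\ell$. It extends over $\DD$, which proves both assertions.
\end{proof}

\section{The distinguished divisor}\label{sec:div}

In this section the chart has the form $U\subset\CC^2\times\CC^k$, $k=n-2$, with a small group $G\ne1$ acting on the first factor. We show that the non-trivial cyclic subgroups of $G$ are admissible.

\subsection{}
Let $z=(z_1,\dots,z_k)$ be the coordinates on $\CC^k$. Take a log resolution of $(U,U\setminus U^\circ)$ and a value of $z$ that is regular for the resolution and for all strata of its boundary. Let $(S,0)$ be the corresponding slice $\CC^2\times\{z\}$, viewed as a germ at its $G$-fixed point.

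For positive functions on $S\cap U^\circ$, we write $\approx$ if their ratio is bounded above and below by powers of $-\log|h|$, where $h$ is an equation of a curve containing $S\setminus U^\circ$. Then
\begin{equation}\label{eq:dz}
\|dz_1\wedge\dots\wedge dz_k\|\approx1.
\end{equation}
The upper bound is Lemma \ref{lem:lower}. For the lower bound, choose local coordinates $(x,y,z)$ on the resolution in which the boundary lies in $\{xy=0\}$. By Lemma \ref{lem:ext}, the norms of the coordinate fields $\partial_{z_i}$ grow at most logarithmically, and their product bounds $\|dz_1\wedge\dots\wedge dz_k\|^{-1}$.

A \emph{model} is a non-trivial composition $\tilde S\to S$ of blow-ups of points over $0$, together with a reduced snc divisor $D$ that contains the pre-image of $S\setminus U^\circ$. For a component $E=\{x=0\}$ of $D$, let
\[0\le\lambda(E)\le\mu(E)\]
be the exponents of $(x\partial_x,\partial_y)$ along a general arc $y={\rm const}$. Thus $\lambda(E)$ and $\lambda(E)+\mu(E)$ are the vanishing orders of the logarithmic forms $\theta$ and $\wedge^2\theta$ along $E$. They depend only on the valuation defined by $E$.

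At a point $p\in E$ we use coordinates with $E=\{x=0\}$ and $D\subset\{xy=0\}$. We write $\lambda,\mu$ for the invariants of $E$ and $\lambda',\mu'$ for those of $\{y=0\}$. If the latter curve is not in $D$, then $\lambda'=0$ and $\mu'=1$.

\begin{lem}\label{lem:det}
On every model the following hold.

{\rm (i)} Near $p$, we have $\|x\partial_x\wedge y\partial_y\|\approx|x|^{\lambda+\mu}|y|^{\lambda'+\mu'}$.

{\rm (ii)} The divisor $K_{\tilde S}+D-\sum(\lambda(E)+\mu(E))E$ has degree $\le0$ on every exceptional curve.

{\rm (iii)} If $E$ is not exceptional, then $\lambda(E)=0$ and $\mu(E)\le1$.
\end{lem}

\begin{proof}
For vectors $\xi,\eta$ tangent to $S$,
\[\|\xi\wedge\eta\|=\|\xi\wedge\eta\wedge\partial_{z_1}\wedge\dots\wedge\partial_{z_k}\|\cdot\|dz_1\wedge\dots\wedge dz_k\|.\]
Take for $\xi,\eta$ a frame of $T_{\tilde S}(-\log D)$. The first factor is then the norm of a section of $\det\kf$ with no zeros outside $D$. By \eqref{eq:dz} and Lemma \ref{lem:ext}, this section is holomorphic on a unipotent cover. So it is a monomial times a generator of $\det\bar\kf$, which proves (i).

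It follows that the negative of the divisor in (ii) represents the $\QQ$-line bundle $\det\bar\kf$. A power of this bundle is generated by Siegel modular forms \cite[Ch.\ V.2]{FC}, so it has degree $\ge0$ on compact curves. Finally, (iii) follows from Lemma \ref{lem:lower}.
\end{proof}

\begin{lem}\label{lem:prim}
On every sufficiently high model, the following holds on a unipotent cover at each point $p$ of each exceptional curve $E$. We have $\lambda>0$ and
\[\theta=\nabla(x^\lambda y^{\lambda'}a)\]
for a holomorphic section $a$ of $\bar\kh$ with $a(p)\ne0$.
\end{lem}

\begin{proof}
Start with any model and a unipotent cover of order $d$ at $p$, with $x_1=x^{1/d}$. As $E$ maps to a point of $B$, Lemma \ref{lem:ext} shows that $\theta(x\partial_x)$ and $\theta(y\partial_y)$ lie in $x_1\bar\kh$. The residue of $\nabla$ is nilpotent, so $\nabla_{x\partial_x}$ is bijective on $x_1\bar\kh$. Hence there is a unique $\Phi\in x_1\bar\kh$ with $\nabla_{x\partial_x}\Phi=\theta(x\partial_x)$. Since $\theta$ is closed, $\nabla_{x\partial_x}$ annihilates $\nabla_{y\partial_y}\Phi-\theta(y\partial_y)$. Therefore $\nabla\Phi=\theta$.

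By uniqueness, $\Phi$ is invariant under the deck group. So the $d$-th powers of its coefficients in an eigenframe generate an ideal on a neighbourhood of $p$ in $\tilde S$. Its zero set contains no curve outside $D$, as $\theta$ is injective there. Finitely many such neighbourhoods cover the exceptional locus, and finitely many point blow-ups make all these ideals locally principal.

On the resulting model, and on all higher ones, $\Phi=x^\alpha y^{\alpha'}a$ with $\alpha>0$ and $a(p)\ne0$. Writing $\nabla=d+N\,dx/x+N'\,dy/y$, we get
\begin{equation}\label{eq:theta}
\theta=x^\alpha y^{\alpha'}\Big(\xi\,\frac{dx}x+\eta\,\frac{dy}y\Big),\qquad
\begin{aligned}\xi(p)&=(\alpha+N)a(p),\\ \eta(p)&=(\alpha'+N')a(p),\end{aligned}
\end{equation}
with holomorphic sections $\xi,\eta$ of $\bar\kf$. As $\xi(p)\ne0$, we conclude that $\alpha=\lambda$ and $\alpha'=\lambda'$.
\end{proof}

\subsection{}
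From now on all models are as in Lemma \ref{lem:prim}. Call an exceptional curve \emph{distinguished} if $\lambda(E)=\mu(E)$. The divisor $Z=\sum\lambda(E)E$ is non-zero and exceptional.

\begin{lem}\label{lem:two}
{\rm (i)} Two distinguished curves do not meet.

{\rm (ii)} If $E$ is exceptional and not distinguished, then $Z\cdot E=0$.
\end{lem}

\begin{proof}
If two distinguished curves meet at $p$, then $\|\xi\wedge\eta\|\approx1$ by Lemma \ref{lem:det}(i). So $\xi(p)$ and $\eta(p)$ are linearly independent. On the other hand,
\[\lambda'\xi(p)-\lambda\eta(p)=(\lambda'N-\lambda N')a(p),\]
and this vector is zero by \eqref{eq:FW}. This contradiction proves (i).

In (ii), the section $\xi\wedge\eta$ vanishes along $E$. So $\eta=\phi\,\xi$ on $E$ near $p$, with $\phi$ holomorphic and invariant under the deck group. By \eqref{eq:theta}, the vector $a(p)$ is an eigenvector of the nilpotent operator $N'-\phi(p)N$ with eigenvalue $\phi(p)\lambda-\lambda'$. Hence $\phi(p)=\lambda'/\lambda$.

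The form $\rho=dx/x+\phi\,dy/y$ is characterized by having residue one along $E$ and the same kernel as the leading term of $\theta$. These local forms therefore glue to a section of $\Omega^1_{\tilde S}(\log D)|_E$. We conclude as in the Camacho--Sad formula. If $h$ is a meromorphic function on $\tilde S$ with ${\rm ord}_E(h)=1$, then $\rho-dh/h$ is a meromorphic one-form on $E$. Its residues add up to
\[0=\sum_p\phi(p)-({\rm div}(h)-E)\cdot E=\sum_p\frac{\lambda'}\lambda+E^2=\frac{Z\cdot E}{\lambda},\]
where $p$ runs through the nodes of $D$ on $E$.
\end{proof}

\begin{prop}\label{prop:dist}
There is exactly one distinguished divisor $E_0$ over $0\in S$. It is the exceptional curve of a weighted blow-up $S'\to S$. On every model, $Z$ is the pull-back of $\lambda(E_0)E_0$ from $S'$, and every exceptional curve $E\ne E_0$ satisfies
\begin{equation}\label{eq:A}
0<\mu(E)-\lambda(E)\le A(E),
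\end{equation}
where $A$ is the log discrepancy with respect to $(S',E_0)$.
\end{prop}

\begin{proof}
As $Z^2<0$, Lemma \ref{lem:two}(ii) shows that every model contains a distinguished curve. Let $\pi\colon\tilde S\to S'$ contract the exceptional curves that are not distinguished. By Artin's criterion, $S'$ is projective over $S$. Put
\[\Theta=\sum_{E\text{ exceptional}}(1-\mu(E)+\lambda(E))E.\]
Its coefficients are at most one, with equality exactly for the distinguished curves. The divisor $K_{\tilde S}+\Theta$ is obtained from the one in Lemma \ref{lem:det}(ii) by adding $2Z$ and subtracting an effective divisor without exceptional components. So $-(K_{\tilde S}+\Theta)$ is $\pi$-nef.

By the Koll\'ar--Shokurov connectedness theorem \cite[Thm.\ 5.48]{KM}, the union of the distinguished curves is connected near each fibre of $\pi$. By Lemma \ref{lem:two}(i), their images in $S'$ are therefore disjoint. These images make up the connected fibre of $S'\to S$, so there is only one, say $E_0$. As the model can be arbitrarily high, $E_0$ is unique among all divisors over $0$. Lemma \ref{lem:two}(ii) now gives $Z=\lambda(E_0)\pi^*E_0$.

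By the negativity lemma \cite[Lem.\ 3.39]{KM}, the divisor $K_{\tilde S}+\Theta-\pi^*(K_{S'}+E_0)$ is effective. This is \eqref{eq:A}. In particular, $(S',E_0)$ is plt.

It is well known that $S'\to S$ is then a weighted blow-up, and we recall why. On the minimal resolution of $S'$, the curve $E_0$ is the only exceptional $(-1)$-curve over $S$. So in the sequence of blow-ups producing this surface, each centre lies on the preceding exceptional curve, and $E_0$ meets at most two other exceptional curves. By the classification of plt surface pairs \cite[Thm.\ 4.15]{KM}, the dual graph of the whole exceptional locus is then a chain. Once a node has been blown up, all later centres must be nodes, for otherwise a vertex of valence three appears. The earlier centres lie on the strict transforms of a smooth curve $\{v=0\}$. Hence all the blow-ups are toric for suitable coordinates $(u,v)$.
\end{proof}

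\subsection{}
It remains to bring in the group.

\begin{prop}\label{prop:adm}
Every non-trivial cyclic subgroup of $G$ is admissible.
\end{prop}

\begin{proof}
The group $G$ acts on $S\cap U^\circ$ by isometries, so it preserves the valuation $E_0$. We may choose the coordinates $u,v$ of the weighted blow-up to be eigenfunctions of the given cyclic subgroup. This is clear if the weights are equal. If $v$ has the larger weight, then the functions of weight at least that of $v$ form an invariant ideal, whose image in $\mathfrak m/\mathfrak m^2$ is a line. Replace $v$ by an eigenfunction in this ideal that spans the line, and $u$ by any complementary eigenfunction. The subgroup is now $\frac1m(1,q)$.

Define $\lambda(w)$, $\mu(w)$, and $A(w)$ for $w\in\QQ_{>0}^2$ by homogeneous extension from the toric divisors. Let $(\Delta_1,\Delta_2)$ be the weight vector of $E_0$ divided by $\lambda(E_0)$. Proposition \ref{prop:dist} gives
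\[\lambda(w)=\min(w_1/\Delta_1,w_2/\Delta_2).\]
Lemma \ref{lem:lower} gives $\lambda(w)\le\min(w_1,w_2)$, so $\Delta_1,\Delta_2\ge1$. On the cone where $\lambda(w)=w_i/\Delta_i$, the toric formula for log discrepancies reads $A(w)=w_j-w_i\Delta_j/\Delta_i$.

Choose a model that dominates a toric resolution of $S'$ and whose boundary contains the two axes. Carrying out the blow-ups of torus fixed points first, we see that the model is toric near two nodes of $D$ on $E_0$. By Lemma \ref{lem:det}(i), the function $\lambda+\mu$ is linear on the two corresponding cones, which lie on the two sides of the ray of $E_0$. By \eqref{eq:A}, on these cones $\mu-\lambda=\kappa_iA$ with rational $0<\kappa_i\le1$. So there $(\lambda,\mu)$ is given by \eqref{eq:adm}.

Let $w\in L$ lie in the interior of one of these cones. For general $c$, the map $t\mapsto(c_1t^{w_1},c_2t^{w_2})\in S$ defines an arc in $B$. Along it, $(u\partial_u,v\partial_v)$ has exponents $\lambda(w),\mu(w)$. Let $e_1,\dots,e_n$ be as in Section \ref{ss:arcs}. The $dz_i$ are invariant sections of $\bar\kf^*$ that annihilate $e_1$ and $e_2$. They are holomorphic by Lemma \ref{lem:lower} and independent at the origin by \eqref{eq:dz}. So the deck group acts trivially on $\bar\kf_0/\langle e_1,e_2\rangle$.

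Hence the eigenvalues of $T$ are $e^{\pm2\pi i\lambda(w)}$, $e^{\pm2\pi i\mu(w)}$, and $2k$ further eigenvalues equal to one. As $T$ is integral, $(\lambda(w),\mu(w))$ is cyclotomic. An open cone meets every coset of every finite index sublattice of $L$, so the pairs \eqref{eq:adm} are cyclotomic for all $w\in L$.
\end{proof}

Together with Propositions \ref{prop:cyc} and \ref{prop:noncyc}, this proves the `only if' part of Theorem \ref{thm:local}(i).

\section{The fundamental group of the fibre}\label{sec:pi}

In this section $X$ is smooth. We use the theorem of Z.\ Xu \cite[Thm.\ 1.2(2)]{Xu} and Liu \cite{Li2}: \emph{a normal complex germ that is the image of a smooth germ under a finite surjection is a quotient singularity.} A general $n$-dimensional submanifold germ $\Sigma\subset X$ through a point of the fibre $X_b$ is finite over $(B,b)$. So $B$ has quotient singularities, and Corollary \ref{cor:finite} proves Theorem \ref{thm:all}(i).

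\subsection{}
We only use neighbourhoods of $b$ for which $X_b\subset X$ is a homotopy equivalence. Let $\Pi=\pi_1(X_b)=\pi_1(X)$ and let $\Lambda\subset\Pi$ be the image of the abelian group $\pi_1(F)$.

\begin{lem}\label{lem:chart}
The subgroup $\Lambda$ is normal, and $\Gamma=\Pi/\Lambda$ is finite. There is a chart $B=U/\Gamma$ for which $Y\to X$ is the \'etale cover with $\pi_1(Y)=\Lambda$.
\end{lem}

\begin{proof}
The group $\pi_1(f^{-1}B^\circ)$ surjects onto $\Pi$. So $\Lambda$ is normal and $\Gamma$ is a quotient of $\pi_1(B^\circ)$. We may assume that $\Sigma\to B$ is finite and that $\pi_1(\Sigma)\to\Pi$ is trivial. The image of $\pi_1(\Sigma\cap f^{-1}B^\circ)$ has finite index in $\pi_1(B^\circ)$ and maps trivially to $\Gamma$. Hence $\Gamma$ is finite.

Let $Y\to X$ be the corresponding cover and $Y\to U\to B$ the Stein factorization. The cover is trivial over $F$ and connected over $X_b$. So $\Gamma$ acts faithfully on $U$ with quotient $B$, and there is a single point $0\in U$ over $b$. As $\Sigma$ lifts to $Y$, the germ $(U,0)$ is the quotient of $\CC^n$ by a small group. By equidimensionality and purity, this quotient map induces a connected \'etale cover of $Y$ that is trivial over $F$. Since $\pi_1(F)$ surjects onto $\pi_1(Y)$, the small group is trivial. So $U$ is smooth, and it remains to linearize the action of $\Gamma$.
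\end{proof}

The group $\Gamma$ need not be small. Write $V=T_0U$, take $U$ sufficiently small, and let $M\subset H_1(F,\ZZ)$ be the subgroup fixed by $\pi_1(U^\circ)$.

\begin{lem}\label{lem:M}
{\rm (i)} The group $M$ embeds $\Gamma$-equivariantly into $V^*$ as a discrete subgroup.

{\rm (ii)} Restriction to $F$ and the polarization identify $H^1(Y,\QQ)$ with $M\otimes\QQ$.

{\rm (iii)} For a general arc of weight $w\in(0,1]^n$, every $T$-invariant class in $H_1(F,\ZZ)$ lies in $M$.
\end{lem}

\begin{proof}
The morphism $Y\to U$ is flat, and the Hamiltonian flows define a homomorphism $T^*U\to{\rm Aut}(Y/U)$. By \cite[Sec.\ 2.2]{dCKS}, it is injective on Lie algebras over every point of $U$, the fibres being taken with their scheme structure. Its kernel $\kk\subset T^*U$ is thus a closed analytic subspace for which $\kk\to U$ is locally an embedding.

Over $U^\circ$, the space $\kk$ is the local system $H_1(F,\ZZ)$, embedded by $\alpha\mapsto\eta_\alpha=\int_\alpha\theta$. Consequently, $\kk\to U$ is a local isomorphism at every point in the closure of $\kk|_{U^\circ}$.

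(i) For $\alpha\in M$, the form $\eta_\alpha$ on $U^\circ$ extends in codimension one by Lemma \ref{lem:ext}, and hence to a section of $\kk$ over $U$. Such a section is determined by its value in the discrete group $\kk_0\subset V^*$.

(ii) Restriction is injective by Lemma \ref{lem:chart}, and its image is monodromy invariant. Conversely, for $\alpha\in M$ the real flow of $\eta_\alpha$ is an action $S^1\times Y\to Y$. Pull back $[\omega]$ and integrate over $S^1$. This gives a class in $H^1(Y,\QQ)$ whose restriction to $F$ is the contraction of $[\omega]$ with $\alpha$.

(iii) Let $\alpha$ be $T$-invariant. By Proposition \ref{prop:exp}, $\eta_\alpha(u_j\partial_{u_j})$ is a single-valued holomorphic function of $t$ that vanishes at $t=0$. So $\eta_\alpha(\partial_{u_j})=O(|t|^{1-w_j})$ is bounded, and $\eta_\alpha$ accumulates at a point of $\kk_0$ as $t\to0$. The local section of $\kk$ through this point extends $\alpha$ to a neighbourhood of $0$. Hence $\alpha\in M$.
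\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}(ii)]
By Lemma \ref{lem:chart}, the group $\Pi$ is virtually abelian. Let $\ell\in\Pi$ have finite order and let $g\in\Gamma$ be its image. Consider the Lagrangian fibration $X'=Y/\langle g\rangle\to U/\langle g\rangle$, for which $\ell\in\pi_1(X')$. Choose $w\in(0,1]^n$ with $g={\rm diag}(e^{2\pi iw_j})$ and a general arc of weight $w$.

By Lemma \ref{lem:M}, every $T$-invariant class in $H^1(F,\QQ)$ extends uniquely to $Y$. The extension is $g$-invariant, as $g$ acts on its restriction through the monodromy of the arc. Dually, $H_T\to H_1(X',\QQ)$ is injective.

The loops of degree one in $\kx^*$ represent all elements of the coset $\ell\Lambda$, and in particular $\ell$. The class of $\ell$ in $H_1(X',\QQ)$ is zero. So $\ell=1$ by Lemma \ref{lem:section}(ii).
\end{proof}

\subsection{}
Thus $\Lambda$ is a lattice. Rational representations of $\Gamma$ are self-dual, so $\Lambda\otimes\QQ\simeq M\otimes\QQ$. If $g\in\Gamma$ has order $r>1$ and $\ell\in\Pi$ is any lift, then
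\begin{equation}\label{eq:lift}
1\ne\ell^r\in\Lambda^g.
\end{equation}
In particular, $g$ has an eigenvalue one on $V$, as was shown by a different method in \cite{MX}.

\begin{prop}\label{prop:cyclic}
Suppose $(B,b)\simeq(W/G\times\CC^k,0)$, where $\dim W\ge2$ and the finite group $1\ne G\subset\GL(W)$ acts freely on $W\setminus\{0\}$. Then $G$ is cyclic and $k\ge1$.
\end{prop}

\begin{proof}
Move $b$ inside $\{0\}\times\CC^k$ to a regular value of $X\to\CC^k$, and apply Lemma \ref{lem:chart} there. The coordinates of $\CC^k$ are $\Gamma$-invariant functions on $U$ with independent differentials. So $\dim V^\Gamma\ge k$.

Let $R\subset\Gamma$ be generated by the quasi-reflections, so that $G\simeq\Gamma/R$ by \cite{Pr}. For $g\notin R$, the image of $V^g\cap U$ lies in ${\rm Sing}(B)$ by the Chevalley--Shephard--Todd theorem. Hence $V^g=V^\Gamma$ has dimension $k$, and Lemma \ref{lem:M} gives $\Lambda^g=\Lambda^\Gamma$. By \eqref{eq:lift}, we have $k\ge1$.

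Suppose such a $g$ lies in $[\Gamma,\Gamma]$, and lift it to $\ell\in[\Pi,\Pi]$. Then $\ell^r\in\Lambda^\Gamma$ is zero in $H_1(\Pi,\QQ)=(\Lambda\otimes\QQ)_\Gamma$. As $\Lambda^\Gamma$ injects into this group, we get a contradiction to \eqref{eq:lift}. So $G$ is abelian. It acts faithfully on an eigenline in $W$ and is therefore cyclic.
\end{proof}

This proves Theorem \ref{thm:all}(iii) and the `only if' part of Theorem \ref{thm:local}(ii).

\subsection{}\label{ss:six}
Now let $n=3$. If $V^\Gamma\ne0$, then $B$ is locally the product of a quotient surface singularity and $\CC$, and Theorem \ref{thm:local}(ii) applies. For the remaining case we use a theorem of Oguiso and Sakurai \cite[Thm.\ 0.1]{OS}. Suppose a finite group acts freely and without translations on an abelian threefold, and the quotient has trivial canonical bundle and no holomorphic one-forms. Then the linear part of the group is a dihedral subgroup of ${\rm SO}(3)$ of order four or eight, and both cases occur.

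\begin{prop}\label{prop:six}
If $n=3$ and $V^\Gamma=0$, then $\Gamma$ is conjugate to one of these two groups.
\end{prop}

\begin{proof}
We begin with a familiar character argument, cf.\ \cite{Katz}. As $\det(1-g)=0$ for all $g\in\Gamma$, we have $1\oplus\wedge^2V\simeq V\oplus\wedge^3V$. So $\wedge^3V$ is trivial and $V\simeq\wedge^2V\simeq V^*$. A self-dual representation with no invariant alternating form is a multiplicity free sum of irreducibles of real type. Write $V=V_0\otimes_\RR\CC$.

By Lemma \ref{lem:M}, the representation $\Lambda\otimes\RR$ embeds into $V_0\oplus V_0$. Let $W\subset V_0$ be the sum of the irreducible summands that occur in it. By \eqref{eq:lift}, every element of $\Gamma$ has an eigenvalue one on $W$. If $\dim W\le2$, then the identity $\sum(-1)^i\wedge^iW=0$ shows that $W$ contains the trivial representation, which is absurd. So every irreducible summand of $V_0$ occurs once or twice in $\Lambda\otimes\RR$.

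The sum of those that occur once is defined over $\QQ$, because Galois conjugate characters have equal multiplicities. Let $\Lambda'$ be its intersection with $\Lambda$. Then $\Lambda'\rtimes\Pi$ is a torsion free extension of $\Gamma$ by $\Lambda'\oplus\Lambda$, and $(\Lambda'\oplus\Lambda)\otimes\RR\simeq V$ as real representations.

This extension defines a free action of $\Gamma$ on the complex torus $V/(\Lambda'\oplus\Lambda)$, whose linear part is the faithful representation $V$. The quotient is K\"ahler, has trivial canonical bundle, and carries no holomorphic one- or two-forms. It is therefore projective, and the theorem of Oguiso and Sakurai applies.
\end{proof}

\section{Examples and the global result}

In this last section we realize all the singularities in our lists by quasi-projective examples and deduce Theorem \ref{thm:global}.

\subsection{}
For each $G$ in \eqref{eq:cyc} and \eqref{eq:noncyc} we construct a Lagrangian fibration $Y\to U$ of a smooth fourfold over a smooth surface, with an equivariant symplectic action of $G$. There will be a fixed point in $U$ at which $G$ acts by the given representation. Then $Y/G$ is a symplectic variety \cite[Prop.\ 2.4]{Be}, and $Y/G\to U/G$ has the required base.

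\smallskip
\emph{Abelian surfaces.} If $G$ acts on an abelian surface $A$ with the given representation on $U=H^0(A,\Omega^1)$, take $Y=T^*A\to U$. For the groups of order $m=8,10,12$ in \eqref{eq:cyc}, use the abelian surface with complex multiplication by $\ZZ[\zeta_m]$ and CM type $\{1,q\}$.

Such an $A$ also exists whenever $G$ is defined over an imaginary quadratic field. This covers $\frac1m(1,\pm1)$ for $m=2,3,4,6$, the groups $Q_8\subset T_{24}\subset{\rm SL}(2,\QQ(i))$, and $Q_{12}\subset{\rm SL}(2,\QQ(\zeta_3))$. It also covers the last two groups in \eqref{eq:noncyc}, which are conjugate to
\[\left\langle\zeta_3,\ \mat01{-1}0,\ \mat{\zeta_3}{\zeta_3^2}{\zeta_3^2}{-\zeta_3}\right\rangle
\quad\text{and}\quad
\left\langle R,\ (1+iR)\mat0110\right\rangle,\quad R=\mat0{-1}1{-1}.\]
For the latter, note that $R$ has order three, and that the second generator inverts $R$ and has square $-i$.

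\smallskip
\emph{Order five.} The elliptic surface over the $t$-line with Weierstrass equation $y^2=x^3+t$ is smooth, with symplectic form $dt\wedge dx/y$. This form is preserved by $g(x,y,t)=(\zeta_5^2x,\zeta_5^3y,\zeta_5t)$. On the product of two copies, $(g,g^q)$ realizes $\frac15(1,q)$.

\smallskip
\emph{Order seven.} The double plane
\[y^2=x_0x_1^5+x_1x_2^5+x_2x_0^5\]
is a smooth K3 surface. It has the symplectic automorphism $(x_0,x_1,x_2,y)\mapsto(\zeta_7x_0,\zeta_7^4x_1,\zeta_7^2x_2,y)$. Let $U$ be the open set of lines in $\PP^2$ with integral pre-image, and let $Y\to U$ be the relative compactified Jacobian of degree zero. By \cite{Mu}, this is a Lagrangian fibration of a symplectic manifold, and the induced automorphism is symplectic. The invariant line $x_2=0$ lies in $U$, as the curve $y^2=x_0x_1^5$ is integral. The nearby lines are $x_2=ux_1+vx_0$, and $(u,v)$ has weights $(5,1)$. This is the group $\frac17(1,3)$.

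\smallskip
Let $E$ be an elliptic curve. Products with copies of $T^*E\to\CC$ give examples for all $n\ge2$. If $G$ is cyclic, let it act faithfully on $E$ by translations, as in \cite{HO}. Then $(Y\times T^*E)/G$ is a symplectic manifold, fibred over $U/G\times\CC$. Taking further products completes the proof of Theorem \ref{thm:local}.

Finally, let $A/\Gamma$ be one of the threefolds of Oguiso and Sakurai from Section \ref{ss:six}. Its cotangent bundle $(A\times\CC^3)/\Gamma$ is fibred over $\CC^3/\Gamma$. Non-conjugate small groups give non-isomorphic germs \cite{Pr}, so together with Proposition \ref{prop:six} this proves Theorem \ref{thm:all}(iv).

\subsection{}
For Theorem \ref{thm:global} we follow the strategy of \cite{Ou,HX} and reduce to $E_8$-singularities. The surface $B$ is projective, $\QQ$-factorial, and klt, and it has Picard number one \cite{Sw}. In particular, it has quotient singularities. The condition in the theorem is clearly necessary, so assume that it holds.

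We first show that every prime divisor $C\subset B$ is Cartier. In a chart $U/G$ with $G$ small, the pre-image of $C$ has a reduced equation $h$ with $g^*h=\chi(g)h$ for a character $\chi$. Let $1\ne g\in G$ and take a general arc $\gamma$ whose weight $w\in(0,1)^2$ corresponds to $g$. By Proposition \ref{prop:exp}, its monodromy has no eigenvalue one. So $\gamma$ lifts to $X$ by Lemma \ref{lem:section}(i). The order of $h\circ\gamma$ in $t$ is the local intersection number of the lift with the Cartier divisor $f^*C$, and hence an integer. This means $\chi(g)=1$. So $h$ descends to $B$, and $C$ is Cartier.

In particular, $K_B$ is Cartier and $B$ has Du Val singularities. Let $\tilde B\to B$ be the minimal resolution. A non-zero holomorphic two-form on $\tilde B$ would pull back to a non-zero degenerate form on $X_{\rm reg}$, so $p_g(\tilde B)=0$. Hence ${\rm Num}(\tilde B)=H^2(\tilde B,\ZZ)/{\rm torsion}$ is unimodular. As all Weil divisors on $B$ are Cartier, the root lattice spanned by the exceptional curves is an orthogonal direct summand. It is therefore unimodular, and all singular points of $B$ are of type $E_8$. By Theorem \ref{thm:local}(i), there are none.

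So $B$ is smooth with $q=p_g=0$ and $b_2=1$, and Noether's formula gives $K_B^2=9$. It is not of general type, because $X$ and the general fibre have Kodaira dimension zero \cite{Ka}. Hence $-K_B$ is ample and $B\simeq\PP^2$, which proves Theorem \ref{thm:global}.

\end{document}
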